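\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\bY}{{\bf Y}}
\newcommand{\bL}{{\bf L}}
\newcommand{\bM}{{\bf M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\rot}{rot}

\title{The spectral gap of stable commutator length\\ on mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bestvina, Bromberg and Fujiwara proved that on a finite index subgroup $G$ of a mapping class group the positive values of stable commutator length are bounded below by a constant depending on $G$. They asked how the bound behaves in large genus. We show that it can be taken independent of $G$, and for closed surfaces we determine it up to a bounded factor. In genus $h$ it is $1/(h\Lambda(2h-2))$, where $\Lambda(n)$ is the largest order of a product of at most $n$ transpositions. In particular it decays like $\exp(-(1+o(1))\sqrt{2h\log h})$.
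\end{abstract}

\section{Introduction and statement of results}

For an element $g$ of a group $G$, let $cl(g)$ be the least number of commutators with product $g$, or $\infty$ if there is no such expression. The {\it stable commutator length} is $\scl_G(g)=\liminf cl(g^k)/k$, and the {\it spectral gap} of $G$ is
$$\gap(G)=\inf\{\scl_G(g)\mid \scl_G(g)>0\}.$$

Let $\Sigma$ be a closed orientable surface of genus $h$, possibly with punctures, with $n=-\chi(\Sigma)>0$. Endo--Kotschick \cite{EK} and Korkmaz \cite{Kor} showed that Dehn twists have positive scl in $MCG(\Sigma)$. For a nonseparating twist on a closed surface the value has order $1/h$; the upper bound is due to Kotschick \cite{Kot}. Calegari--Fujiwara \cite{CF} obtained a gap for pseudo-Anosov classes, which Webb \cite{Webb} made computable using bounds exponential in $n$. Bestvina--Bromberg--Fujiwara \cite{BBF16} treated all elements of a finite index subgroup $G<MCG(\Sigma)$. They proved that $\scl_G(g)>0$ exactly when some chiral class of Nielsen--Thurston components of $g$ is {\it essential}, and that $\gap(G)>0$. Their bound depends on $G$, and their argument passes to a further subgroup whose index grows with $h$. In \cite[Section 4.2]{BBF16} they ask for the behavior of $\gap(MCG(\Sigma))$ as $h\to\infty$.

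The answer involves a variant of Landau's function. Write $q\,\|\,M$ if $q>1$ is the full power of some prime in $M$, and set
$$\kappa(M)=\sum_{q\|M}(q-1),\qquad \Lambda(n)=\max\{M\mid \kappa(M)\le n\}.$$
Thus $\Lambda(n)$ is the largest order of a product of at most $n$ transpositions, and $\log\Lambda(n)\sim\sqrt{n\log n}$.

\begin{thmA}
There is an absolute constant $C$ with the following property. If $\Sigma$ is closed of genus $h\ge2$, then every finite index subgroup $G<MCG(\Sigma)$ satisfies
$$\gap(G)\ge\frac1{C\,h\,\Lambda(2h-2)},\qquad\text{while}\qquad \gap(MCG(\Sigma))\le\frac1{(h-1)\,\Lambda(2h-2)}.$$
\end{thmA}

So the gap decays faster than any power of $h$, and passing to a subgroup of finite index never lowers it by more than an absolute factor. The next theorem allows punctures and shows that the rapid decay comes only from fractional twisting. For a $G$-orbit $\cO$ of curves, let $a_\cO(g)\in\Q$ be the total twisting of $g$ about its reducing curves in $\cO$ (see Section \ref{s:NT}).

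\begin{thmB}
Let $G<MCG(\Sigma)$ have finite index and let $g\in G$. With $C$ an absolute constant:
\begin{enumerate}[(i)]
\item If $g$ has an essential class of pseudo-Anosov components, then $\scl_G(g)\ge 1/(Cn^4)$. If moreover $g$ is pseudo-Anosov, then $\scl_G(g)\ge1/(Cn^3)$.
\item Otherwise $\scl_G(g)\ge\max_\cO|a_\cO(g)|/(Cn^2)$, and $\scl_G(g)=0$ if all $a_\cO(g)$ vanish.
\item $\gap(G)$ has a positive lower bound that depends only on $n$ and has the form $\exp(-(1+o(1))\sqrt{n\log n})$. This is asymptotically sharp for $G=MCG(\Sigma)$ when the number of punctures is $o(h)$.
\end{enumerate}
\end{thmB}

We do not claim that the exponents in (i) and (ii) are optimal, and we do not determine the order of the gap for surfaces with many punctures.

The main tool is a counting quasi-morphism for families of subsurfaces that may be disjoint from one another. It is defined on $G$ itself and has polynomial defect. It draws on the counting functions of Epstein--Fujiwara \cite{EF}, the projection axioms of \cite{BBF15} and the forcing sequences of \cite{BBFS}. This gives Theorem A up to a power of $h$. To remove the loss we build a second quasi-morphism from signatures, and show by an arithmetic argument that it detects every nearly extremal element. Comparing signature cocycles is a known source of quasi-morphisms; see \cite{GG,CHH,CMS}.

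\medskip
{\it Convention.} The letter $C$ denotes an absolute constant whose value may change from line to line. The letter $p$ denotes a prime.

\section{Review}

\subsection{scl}

The {\it defect} of $H:G\to\R$ is $D(H)=\sup|H(ab)-H(a)-H(b)|$, and $H$ is a {\it quasi-morphism} if this is finite. The homogenization $g\mapsto\lim H(g^k)/k$ has defect at most $2D(H)$. Homogeneous quasi-morphisms are conjugation invariant, are additive on commuting elements, and descend to quotients by finite normal subgroups. Bavard duality states that
$$\scl_G(g)=\sup_H\frac{|H(g)|}{2D(H)},$$
the supremum being over homogeneous $H$. Here a homomorphism contributes $\infty$ if it is nonzero on $g$, and $0$ otherwise. See \cite{Cal} for these facts.

\subsection{Curve graphs}

We regard a non-annular subsurface $S$ as a punctured surface. Its complexity $\xi(S)\le\frac32|\chi(S)|$ is the number of curves in a pants decomposition; it is strictly monotone under inclusion. Two subsurfaces {\it overlap} if the boundary of each cuts the other. We write $\pi_S$ and $d_S$ for the projection to the curve graph $\cC(S)$ and the distance there \cite{MM2}. We need the following facts, all with absolute constants.

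\begin{enumerate}[(C1)]
\item $\cC(S)$ is $\delta$-hyperbolic with $\delta$ absolute \cite{MM1,HPW}. A pseudo-Anosov class $f$ of $S$ acts hyperbolically, and its two laminations are joined by a geodesic \cite[Proposition 7.6]{MM2}. Its translation length satisfies $\tau(f)\ge1/(C\chi(S)^2)$ \cite{GT}.
\item If $\xi(S)\ge2$, $r\ge1$ and $d_S(a,b)\ge Cr$, then at most $r^2C^{\xi(S)}$ mapping classes of $S$ move both $a$ and $b$ by at most $r$.
\item Let $X$ be the set of finite filling collections of curves in $\Sigma$ with pairwise intersection numbers at most $4$. Every multicurve extends to some $x\in X$, and every $\pi_S(x)$ has diameter at most $C$. If $S,S'$ overlap, then $\min\{d_S(x,\partial S'),d_{S'}(x,\partial S)\}\le C$. This is Behrstock's inequality with Leininger's constant \cite[Lemma 2.13]{Man}. For $x,y\in X$, only finitely many $S$ have $d_S(x,y)>C$ \cite[Section 5.1]{BBF15}, \cite{Wat}.
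\end{enumerate}

Statement (C2) is Webb's effective acylindricity \cite{Webb}. Indeed, take two curves at distance $3$ in the middle of a tight geodesic from $a$ to $b$. Their images under such a mapping class lie in $Cr$ slices of tight geodesics. Webb shows that each slice has at most $C^{\xi(S)}$ elements, and that the stabilizer of a filling pair has order at most $C\xi(S)$.

\subsection{The Nielsen--Thurston decomposition}\label{s:NT}

Fix $G<MCG(\Sigma)$ of finite index and $g\in G$. The components of the complement of the canonical reducing multicurve of $g$ are its {\it pieces}. The first return map of $g$ to a piece is periodic or pseudo-Anosov. For sufficiently divisible $N$ there is a decomposition into commuting elements of $G$,
$$g^N=\prod_i f_i\prod_c T_c^{Nt_c}$$
\cite[Section 4]{BBF16}. Here $c$ runs over the reducing curves, $T_c$ is the Dehn twist, and $t_c=t_c(g)\in\Q$. Each $f_i$ is {\it untwisted}: it is supported on one piece, is pseudo-Anosov there, and fixes the prongs at the boundary with no twisting. An untwisted class is determined by its restriction to its support, and its powers and conjugates are untwisted. For a $G$-invariant set $\cO$ of curves put
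$$a_\cO(g)=\sum_{c\in\cO}t_c(g).$$
When $\cO$ is the set of all nonseparating curves we write $a_{ns}(g)$.

An {\it axis} is a triple $Y=(S,\lambda^-,\lambda^+)$, where $\lambda^\pm$ are the laminations of a pseudo-Anosov class of a subsurface $S$, called the {\it support}. Let $E_Y$ be the restriction to $S$ of the stabilizer of $Y$ in $G$. The stretch factor gives an epimorphism $\nu_Y:E_Y\to\Z$ with finite kernel, positive on the elements that attract to $\lambda^+$.

A {\it class} is a $G$-orbit $\bY$ of axes. Exchanging $\lambda^\pm$ gives the class $\overline\bY$, and $\bY$ is {\it chiral} if $\bY\ne\overline\bY$. Let $\tau_\bY$ be the translation length on $\cC(S)$ of an element with $\nu_Y=1$. For chiral $\bY$ put
$$b_\bY(g)=\sum\nu_Y(e)\in\Z.$$
The sum has one term for each $g$-orbit of pieces on which the first return map $e$ is pseudo-Anosov and fixes an axis $Y\in\bY$. The class $\bY$ is {\it essential} for $g$, in the sense of \cite{BBF16}, exactly when $b_\bY(g)\neq0$.

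Let $H$ be a homogeneous quasi-morphism on $G$. Two elements of $E_Y$ with the same value of $\nu_Y$ have a common power. Hence $H(\bY)=H(f)/\nu_Y(f)$ does not depend on $Y\in\bY$ or on the untwisted $f\in G$ with axis $Y$. Also $H(\overline\bY)=-H(\bY)$. For an orbit $\cO$ of curves put $H(\cO)=H(T_c^N)/N$, where $c\in\cO$ and $T_c^N\in G$. Additivity gives
\begin{equation}\label{e:H}
H(g)=\sum_{\bY}b_\bY(g)H(\bY)+\sum_\cO a_\cO(g)H(\cO),
\end{equation}
where the first sum has one term for each chiral pair $\{\bY,\overline\bY\}$.

\subsection{Landau's estimate}

Put $R=\sqrt{n\log n}$ and let $n\to\infty$. By the prime number theorem,
$$\sum_{p\le R}\log p\sim R,\qquad \sum_{p\le R}p\sim \tfrac12R\,\pi(R)\sim n.$$
{\it Almost all primes} will mean all but $o(\pi(R))$ of the primes $p\le R$. A set of primes $p\le R$ has $o(\pi(R))$ elements exactly when its sum is $o(n)$. The following is a form of Landau's argument \cite{Lan}; $\varphi$ is Euler's function.

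\begin{lemma}\label{l:landau}
Suppose $\sum_{q\|M}(\varphi(q)-1)\le n$. Then $\log M\le(1+o(1))R$. If $\log M\ge(1-o(1))R$, then almost all primes divide $M$. In addition, $\log\Lambda(n)\sim R$.
\end{lemma}

\begin{proof}
Only $O(n^{1/3})$ of the $q\,\|\,M$ are not prime, and they contribute $o(R)$ to $\log M$. Put $\rho=R/\log R$. Since $\sum_{p|M}(p-2)\le n$,
$$\log M\le o(R)+\frac n\rho+\sum_{p|M}\Big(\log p-\frac{p-2}\rho\Big).$$
We have $n/\rho\sim R/2$. The sum of the positive parts of the summands, taken over all primes, is also asymptotic to $R/2$. This gives the upper bound.

If $\epsilon\pi(R)$ primes $p\le R$ fail to divide $M$, then a third of them lie in $[\epsilon R/4,(1-\epsilon/4)R]$. Omitting these lowers the sum by at least $\epsilon^2R/C$, which proves the second claim. Finally, the product of the primes up to $(1-o(1))R$ gives the lower bound for $\Lambda(n)$.
\end{proof}

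\section{Construction of quasi-morphisms}

\subsection{Counting along itineraries}

Let a group $G$ act on nonempty sets $X$ and $\bY$, preserving a symmetric irreflexive relation $\pitchfork$ on $\bY$, called {\it transversality}. Points of $X$ count as transverse to every element of $\bY$. Suppose that for $Y\in\bY$ and $A,B$ transverse to $Y$ we have a real number $\Delta_Y(A,B)=-\Delta_Y(B,A)$, given $G$-invariantly. Write $d_Y=|\Delta_Y|$. We assume the following, for some $\theta>0$ and integers $w,m\ge1$.

\begin{enumerate}[(P1)]
\item $|\Delta_Y(A,B)+\Delta_Y(B,B')+\Delta_Y(B',A)|\le\theta$.
\item If $Y\pitchfork Z$ and $x\in X$, then $\min\{d_Y(x,Z),d_Z(x,Y)\}\le\theta$.
\item For $x,y\in X$, only finitely many $Y$ have $d_Y(x,y)>10\theta$.
\item A set of pairwise non-transverse elements of $\bY$ has size at most $w$. If $Y_1,Z_1,\dots,Y_k,Z_k\in\bY$ are distinct, $Y_i\pitchfork Z_i$ for all $i$, and $Z_i$ is not transverse to $Y_j$ for $i<j$, then $k\le m$.
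\end{enumerate}

\begin{prop}\label{p:count}
There is a homogeneous quasi-morphism $H$ on $G$ with $D(H)\le C\theta w(w+m)$ and the following property. Suppose $g\in G$, $x\in X$ and $Y_0\in\bY$ satisfy $d_Y(x,g^kx)\le10\theta$ for all $k>0$ and all $Y\ne Y_0$. Then $H(g)=\lim_k\Delta_{Y_0}(x,g^kx)/k$.
\end{prop}

\begin{proof}
Rescale so that $\theta=1$, and put $K=40w$. Suppose $Y\pitchfork Z$ and $d_Y(x,y),d_Z(x,y)>3$. By (P1) and (P2) the two conditions
\begin{equation}\label{e:order}
d_Z(x,Y)\le1,\qquad d_Y(y,Z)\le1
\end{equation}
are equivalent. An {\it itinerary} from $x$ to $y$ is a finite sequence $P$ of distinct elements $Y$ with $\Delta_Y(x,y)>10$, such that \eqref{e:order} holds whenever $Y$ precedes $Z$ and $Y\pitchfork Z$. Subsequences of itineraries are itineraries.

For $Y\in P$, let $Y^-$ be the last earlier term transverse to $Y$, or $x$ if there is none. Let $Y^+$ be the first later term transverse to $Y$, or $y$ if there is none. The {\it score} of $P$ is
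$$s(P)=\sum_{Y\in P}\big(\Delta_Y(Y^-,Y^+)-K\big).$$
By (P1) and \eqref{e:order}, the summand of $Y$ is within $4$ of $\Delta_Y(x,y)-K$. Let $N(x,y)\ge0$ be the maximal score, which exists by (P3). Set $\Phi(x,y)=N(x,y)-N(y,x)$. We will show that
\begin{equation}\label{e:cocycle}
\Phi(x,y)+\Phi(y,z)+\Phi(z,x)\le Cw(w+m).
\end{equation}
Exchanging $y$ and $z$ then bounds the absolute value. It follows that $g\mapsto\Phi(x,gx)$ is a quasi-morphism whose homogenization $H$ does not depend on $x$. Under the hypothesis of the proposition only $Y_0$ can occur in an itinerary between $x$ and $g^kx$. So $\Phi(x,g^kx)$ is within $K$ of $\Delta_{Y_0}(x,g^kx)$, as required.

{\bf Step 1.} {\it In an itinerary of maximal score every term has $\Delta_Y(x,y)\ge20$.}
Deleting $Y$ changes the summand of another term $Z$ only if $Z^+=Y$ or $Z^-=Y$. The terms of each kind are pairwise non-transverse, so at most $2w$ summands change, each by at most $8$. Maximality gives $\Delta_Y(x,y)+4-K\ge-16w$.

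{\bf Step 2.} {\it The tripod.}
Fix $x,y,z$. Let $\bL_x=\{Y\mid d_Y(y,z)\le3\}$, define $\bL_y$ and $\bL_z$ similarly, and let $\bM$ consist of the remaining elements of $\bY$. By (P1) and (P2):
\begin{equation}\label{e:leg}
\text{if $Y\pitchfork Z$, \ $d_Y(x,y),d_Y(x,z)>3$ \ and \ $d_Y(x,Z)\le1$, \ then $Z\in\bL_x$.}
\end{equation}
Indeed, both $d_Y(y,Z)$ and $d_Y(z,Z)$ exceed $1$, so $d_Z(y,Y),d_Z(z,Y)\le1$. Similarly, if $Y\in\bM$ and $Z\pitchfork Y$, then at least two of the three points have $d_Y(\,\cdot\,,Z)>1$, so $Z\notin\bM$. Hence $|\bM|\le w$. Write $\mu(x,y)=\sum_{Y\in\bM}\max\{\Delta_Y(x,y),0\}$.

{\bf Step 3.} {\it Cutting.}
Let $P$ be an itinerary of maximal score from $x$ to $y$. By Step 1 each term lies in exactly one of $\bL_x,\bM,\bL_y$. Let $P^x$ and $P^y$ be the subsequences in $\bL_x$ and $\bL_y$, scored as itineraries from $x$ to $y$. We claim that
\begin{equation}\label{e:cut}
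N(x,y)\le s(P^x)+s(P^y)+\mu(x,y)+16wm.
\end{equation}
Every $Y\in P^x$ has $\Delta_Y(x,z)\ge16$. So by \eqref{e:leg}, all earlier terms of $P$ transverse to $Y$ lie in $P^x$. The summand of $Y$ is therefore the same in $P$ and in $P^x$, unless $Y^+$ (computed in $P$) is a term outside $P^x$. Call such $Y$ {\it exceptional}.

To each exceptional $Y$ attach the half-open interval $[Y,Y^+)$ of positions in $P$. Intervals with a common position have pairwise non-transverse initial terms, so there are at most $w$ of them. Hence the intervals can be split into $w$ families of pairwise disjoint intervals. List one family in order as $Y_1,Y_1^+,Y_2,Y_2^+,\dots$. For $i<j$ the term $Y_i^+$ precedes $Y_j$ and lies outside $P^x$, so it is not transverse to $Y_j$. By (P4) the family has at most $m$ members.

Thus at most $wm$ summands of $P^x$ change, each by at most $8$. The same holds for $P^y$. The terms in $\bM$ contribute at most $\mu(x,y)$, and \eqref{e:cut} follows.

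{\bf Step 4.} {\it Pasting.}
Let $Q$ be an itinerary of maximal score from $y$ to $z$, and let $Q^z$ be its subsequence in $\bL_z$. Form the sequence consisting of $P^x$, then the $Y\in\bM$ with $\Delta_Y(x,z)>10$, then $Q^z$. Its terms are distinct and have $\Delta_Y(x,z)>10$.

This is an itinerary from $x$ to $z$. For two terms of $P^x$ the first condition in \eqref{e:order} is inherited from $P$. For two terms of $Q^z$ the second is inherited from $Q$. Suppose the conditions failed for $Y\in P^x$ and a transverse term $Z\notin P^x$. Then (P2) would give $d_Y(x,Z)\le1$, and \eqref{e:leg} would give $Z\in\bL_x$, which is false. Pairs whose later term is in $Q^z$ are handled symmetrically.

The summand of $Y\in P^x$ changes only if no later term of $P^x$ is transverse to $Y$. There are at most $w$ such terms, and each summand changes by at most $12$. The same holds for $Q^z$. Therefore
\begin{equation}\label{e:paste}
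N(x,z)\ge s(P^x)+s(Q^z)+\mu(x,z)-w(K+34).
\end{equation}

Now add the three cyclic versions of \eqref{e:cut} and subtract the three cyclic versions of \eqref{e:paste}. All six scores cancel. The terms in $\mu$ combine to
$$\sum_{Y\in\bM}\big(\Delta_Y(x,y)+\Delta_Y(y,z)+\Delta_Y(z,x)\big)\le w.$$
This proves \eqref{e:cocycle}.
\end{proof}

In the applications $X$ is the set in (C3). Each $Y\in\bY$ has a support in $\Sigma$, and distinct elements are transverse when their supports overlap or coincide. Otherwise the supports are disjoint.

In this situation we may take $m=4n$. Given a sequence as in (P4), choose intersecting curves $y_i,z_i$ in the supports of $Y_i,Z_i$. Let $U_i$ be the possibly disconnected subsurface filled by $y_i,\dots,y_k$. The curve $z_i$ misses $U_{i+1}$, so $y_i$ is not homotopic into $U_{i+1}$. There are three possibilities.
\begin{itemize}
\item $y_i$ has an essential arc in a non-annular component of $\Sigma-U_{i+1}$. Then $|\chi(U_i)|>|\chi(U_{i+1})|$.
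\item $y_i$ misses $U_{i+1}$. Then the largest multicurve in $U_i$ is larger than that in $U_{i+1}$.
\item $y_i$ leaves $U_{i+1}$ only through annuli. Then the largest multicurve missing $U_i$ is smaller than that missing $U_{i+1}$.
\end{itemize}
These three quantities are monotone in $i$ and are bounded by $n$, $\frac32n$ and $\frac32n$. So $k\le4n$.

\subsection{Dehn twists}

\begin{prop}\label{p:twist}
For every $G$-orbit $\cO$ of curves there is a homogeneous quasi-morphism $H$ on $G$ with $D(H)\le Cn^2$, $H(\cO)=1$, and $H(\cO')=0$ for all other orbits $\cO'$.
\end{prop}

\begin{proof}
Take $\bY=\cO$, with annular supports. Let $\Delta_c(A,B)$ be the midpoint of the range of algebraic intersection numbers between arcs of $\pi_c(A)$ and arcs of $\pi_c(B)$ in the annular cover. This is additive up to an absolute error, and its absolute value is the distance in $\cC(c)$ up to an absolute error \cite[Section 2.4]{MM2}. So by (C3) the axioms hold with $\theta=C$, $w\le\frac32n$ and $m=4n$.

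Given a curve $c'$, choose $x\in X$ containing it. Then $\Delta_{c'}(x,T_{c'}^kx)=k+O(1)$, with a suitable sign convention. For $c\neq c'$ the twist $T_{c'}$ fixes a curve crossing $c$. This curve is $c'$ itself if $c'$ crosses $c$; otherwise $T_{c'}$ fixes $c$ as well. In both cases $d_c(x,T_{c'}^kx)\le C$. Now apply Proposition \ref{p:count}.
\end{proof}

\subsection{Pseudo-Anosov classes}

Although the count in (C2) is exponential in the complexity, it yields a linear bound on the overlap of axes.

\begin{lemma}\label{l:overlap}
Let $f,f'$ be pseudo-Anosov classes of $S$ with different pairs of laminations and with translation lengths at most $\tau$. Let $\ell,\ell'$ be geodesics in $\cC(S)$ joining their fixed points. Then the projection of $\ell'$ to $\ell$ has diameter at most $C|\chi(S)|(\tau+1)$.
\end{lemma}

\begin{proof}
For the two surfaces with $\xi(S)=1$ this is contained in \cite[Section 2.5]{BBF16}, so assume $\xi(S)\geq2$. Put $T=\tau+C$. Choose powers $a$ of $f$ and $b$ of $f'$ with translation lengths in $[T,2T]$. Two hyperbolic isometries with different fixed sets and with translation lengths above a fixed multiple of $\delta$ freely generate a semigroup, possibly after inverting one or both \cite[Proposition 11.1]{BF}. We may assume that $a,b$ do so.

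Let $r\geq1$, and suppose the diameter in question exceeds $CrT$. Then $\ell$ has a segment of comparable length within distance $C$ of $\ell'$. Parametrize $\ell$ by arc length. Away from the ends of this segment, $a$ and $b$ move $\ell(t)$ to within $C$ of $\ell(t+\tau_a)$ and $\ell(t+\tau_b)$. Here $\tau_a,\tau_b$ are the signed translation lengths.

Consider the positive words with $r$ letters $a$ and $r$ letters $b$. There are at least $2^r$ of them. Each moves every point $\ell(t)$ of the middle third of the segment to within $Cr$ of $\ell(t+r\tau_a+r\tau_b)$. Fix one such word $u_0$. As $u$ varies, the elements $u_0^{-1}u$ are distinct, and they move both ends of the middle third by at most $Cr$. By (C2) we get $2^r\le r^2C^{\xi(S)}$. This fails when $r$ is a large enough absolute multiple of $\xi(S)$.
\end{proof}

The {\it size} of a class $\bY$ with support $S$ is the pair $(\xi(S),\tau_\bY)$, ordered lexicographically.

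\begin{prop}\label{p:pA}
Let $\bY$ be a chiral class and put $\tau=\tau_\bY$. There is a homogeneous quasi-morphism $H$ on $G$ such that
\begin{enumerate}[(a)]
\item $D(H)\le Cn^2(\tau+1)$, and $D(H)\le Cn(\tau+1)$ if the support is $\Sigma$;
\item $H(\bY)=\tau$, and $H(\cO)=0$ for every orbit $\cO$ of curves;
\item $H(\bY')=0$ for every class $\bY'\ne\bY,\overline\bY$ of size at most that of $\bY$.
\end{enumerate}
\end{prop}

\begin{proof}
For $Y=(S,\lambda^-,\lambda^+)\in\bY$, let $\ell_Y$ be an oriented geodesic from $\lambda^-$ to $\lambda^+$. We project to $\ell_Y$, by nearest points, the following subsets of $\cC(S)$:
\begin{itemize}
\item the set $\pi_S(x)$, for $x\in X$;
\item the set $\pi_S(\partial S')$, for an axis whose support $S'$ overlaps $S$;
\item the geodesic $\ell_Z$, for an axis $Z\ne Y$ with support $S$.
\end{itemize}
In the last case chirality ensures that $Z$ is not $Y$ reversed, so Lemma \ref{l:overlap} applies. Let $\Delta_Y(A,B)$ be the midpoint of the range of signed distances from the projection of $A$ to that of $B$. The range is taken over all choices of geodesics, so that $\Delta$ is $G$-invariant.

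Put $\theta=C|\chi(S)|(\tau+1)$. All the projections have diameter at most a small fraction of $\theta$, which gives (P1). Axiom (P2) follows from (C3) for overlapping supports. For equal supports it is the usual inequality for two geodesics with bounded mutual projections in a hyperbolic space.

For (P3), only finitely many supports occur, by (C3). An axis with support $S$ and $d_Y(x,y)>10\theta$ follows a subsegment of length $9\theta$ of a fixed geodesic from $\pi_S(x)$ to $\pi_S(y)$. By Lemma \ref{l:overlap} no two axes follow the same subsegment, so there are finitely many. Finally, (P4) holds with $w\le n/|\chi(S)|$ and $m=4n$, and with $w=m=1$ if $S=\Sigma$. Proposition \ref{p:count} gives $H$ and (a).

Let $f\in G$ be untwisted, with axis $Y'$ and support $S'$, in $\bY$ or in a class as in (c). Choose $x\in X$ containing $\partial S'$ and a vertex of $\ell_{Y'}$. Let $Y\in\bY$ have support $S$, with $Y\ne Y'$. By the assumption on size, $S$ is not properly contained in $S'$. So there are three cases.
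\begin{itemize}
\item $S$ is disjoint from $S'$. Then $f$ acts trivially on $\cC(S)$.
\item $\partial S'$ cuts $S$. Then every $\pi_S(f^kx)$ contains $\pi_S(\partial S')$.
\item $S=S'$. Then $\pi_S(f^kx)$ stays near $\ell_{Y'}$. The class of $Y'$ has translation length at most $\tau$, so Lemma \ref{l:overlap} applies.
\end{itemize}
In each case $d_Y(x,f^kx)\le10\theta$. If $Y'\in\bY$, then also $\Delta_{Y'}(x,f^kx)/k\to\nu_{Y'}(f)\tau$. This proves (c) and the first half of (b). For a twist about $c$, choose $x$ containing $c$ and argue as in the first two cases.
\end{proof}

\subsection{A quasi-morphism from signatures}

\begin{prop}\label{p:sig}
Let $\Sigma$ be closed of genus $h\ge2$. There is a homogeneous quasi-morphism $H_0$ on $MCG(\Sigma)$ with $D(H_0)\le32h$ that equals $1$ on nonseparating twists and $0$ on separating twists.
\end{prop}

\begin{proof}
Let $\Sigma'\to\Sigma$ be the mod $2$ homology cover. Call its degree $d$; its genus is at most $dh$. Let $\Gamma$ be the group of isotopy classes of lifts of orientation preserving diffeomorphisms of $\Sigma$. It is an extension of $MCG(\Sigma)$ by the finite deck group, so $H_1(\Gamma;\Q)=0$. For a compact oriented surface $F$, a homomorphism $\pi_1(F)\to\Gamma$ determines bundles $E$ and $E'$ over $F$ with fibers $\Sigma$ and $\Sigma'$, and a $d$-fold covering $E'\to E$. Write $\sigma$ for the signature.

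Let $\omega(a,b)=\sigma(E')/d-\sigma(E)$, where $F$ is a pair of pants with monodromies $a,b\in\Gamma$. This is a combination of two Meyer cocycles \cite{Mey}. Meyer's cocycle in genus $h$ is bounded by $2h$, so $|\omega|\le4h$. It also satisfies $\omega(a,b)=\omega(b,a)$ and $\omega(a,1)=\omega(a,a^{-1})=0$.

The signature of closed $4$-manifolds is multiplicative under finite covers. So $\omega$ vanishes on $H_2(\Gamma)$, and $\omega(a,b)=\psi(a)+\psi(b)-\psi(ab)$ for some $\psi:\Gamma\to\R$. By the identities above, $\psi$ is a class function and $\psi(a^{-1})=-\psi(a)$. If $F$ has one boundary component, with monodromy $a$, then cutting $F$ into pants and using Novikov additivity gives
\begin{equation}\label{e:psi}
\sigma(E')/d-\sigma(E)=\pm\psi(a),
\end{equation}
with a fixed sign. The homogenization $\hat\psi$ has defect at most $8h$ and descends to $MCG(\Sigma)$.

Let $c$ be a curve. Put $j=2$ if $c$ is nonseparating and $j=1$ otherwise. The preimage of $c$ has $d/j$ components, each covering $c$ with degree $j$. The product $t\in\Gamma$ of the twists about them is a lift of $T_c^j$.

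Let $k$ be large and divisible enough that $t^k\in[\Gamma,\Gamma]$. Take a holomorphic family of curves over the disk in which $c$ is pinched, with local equation $zw=s^{jk}$ at the singular point. The cover extends to a family with $d/j$ singular points $z'w'=s^k$, where $z=z'^j$ and $w=w'^j$. It is unramified away from these points. The monodromy is $t^{\pm k}$, so we may close up both families with bundles $E'\to E$ as in \eqref{e:psi}.

Remove cone neighborhoods of the singular points. This gives a $d$-fold covering $W'\to W$ of almost complex $4$-manifolds bounded by lens spaces. The second Betti numbers of $W-E$ and $W'-E'$ are bounded independently of $k$. Hence
$$\sigma(W')/d-\sigma(W)=\pm\psi(t^k)+O(1).$$

Let $V$ and $V'$ be the closed almost complex manifolds obtained by resolving the singular points. A point $zw=s^N$ is replaced by a chain of $N-1$ spheres of square $-2$. The class $c_1$ vanishes on these spheres, and lens spaces are rational homology spheres. So $c_1^2(V')=d\,c_1^2(V)$. Each chain adds $-(N-1)$ to $\sigma$ and $N$ to $\chi$. The formula $c_1^2=3\sigma+2\chi$ now gives
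$$3\sigma(W')+2\chi(W')+\frac dj(3-k)=d\big(3\sigma(W)+2\chi(W)+3-jk\big).$$
Since $\chi(W')=d\chi(W)$, we obtain
$$\sigma(W')/d-\sigma(W)=-\frac k3\Big(j-\frac1j\Big)+1-\frac1j.$$
Letting $k\to\infty$ gives $|\hat\psi(T_c)|=\frac13(1-j^{-2})$. This is $\frac14$ for nonseparating $c$ and $0$ for separating $c$. Take $H_0=\pm4\hat\psi$.
\end{proof}

\section{Stable commutator length on mapping class groups}

Throughout this section $G<MCG(\Sigma)$ has finite index and $g\in G$.

\begin{proof}[Proof of Theorem B(i) and (ii)]
Suppose $g$ has an essential class. Choose one, $\bY$, of maximal size, and take $H$ from Proposition \ref{p:pA}. By \eqref{e:H}, $|H(g)|=|b_\bY(g)|\tau_\bY\ge\tau_\bY$. Part (i) follows from Bavard duality and (C1). If there is no essential class, then the first sum in \eqref{e:H} vanishes for every $H$, and Proposition \ref{p:twist} gives (ii).
\end{proof}

It remains to control the denominators of the numbers $a_\cO=a_\cO(g)$. Until Section \ref{s:lower} we assume that {\it $g$ has no essential class of axes and has at least one reducing curve.}

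\subsection{Rotation numbers}

Each reducing curve has two {\it sides}, which are punctures of pieces. Let $u$ be a periodic or pseudo-Anosov class of a piece $S$ that is the restriction of an element of $G$. Let $\cO$ be a $G$-invariant set of curves. For each cycle of $u$ on the sides in $S$ of curves in $\cO$, take the rotation number of the first return map on the circle of directions. Let $\rot_\cO(u)\in\Q/\Z$ be the sum of these numbers.

This is invariant under conjugation by $G$. It is a homomorphism on each finite cyclic group. It is also a homomorphism on each $E_Y$, since $E_Y$ permutes the cyclically ordered sets of prongs at the punctures.

Divide the pieces into {\it blocks}. A block is either a $g$-orbit of periodic pieces, or the set of all pseudo-Anosov pieces whose axes belong to a given pair $\{\bY,\overline\bY\}$. The pieces in a block $B$ are homeomorphic. Let $|B|$ be the sum of $|\chi|$ over them, so that $\sum_B|B|=n$.

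\begin{lemma}\label{l:blocks}
For each block $B$ there are a piece $S_B\in B$ and a periodic class $u_B$ of $S_B$ such that, for every $G$-invariant set $\cO$,
$$2a_\cO\equiv\sum_B\rot_\cO(u_B)\pmod\Z.$$
For a periodic block, $u_B$ is the square of the first return map. For a pseudo-Anosov block, $u_B\in\ker\nu_Y$, where $Y$ is the axis of $S_B$.
\end{lemma}

\begin{proof}
Suppose a reducing curve $c$ has a $g$-orbit of length $r$. This orbit contributes $rt_c(g)=t_c(g^r)$ to $a_\cO$. If $g^r$ preserves the sides of $c$, then its twisting on an annulus about $c$ is, modulo $\Z$, the sum of the rotation numbers at the two sides. (We orient the circles of directions so that the sign is correct.) If $g^r$ exchanges the sides, the same statement for $g^{2r}$ shows that $2t_c(g^r)$ is twice the rotation number of the single cycle of sides. In both cases we get
$$2a_\cO\equiv2\sum\rot_\cO(e),$$
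summed over the first return maps $e$, one for each $g$-orbit of pieces.

For a periodic block put $u_B=e^2$. For a pseudo-Anosov block, use $G$ to conjugate all its first return maps into a single group $E_Y$, and let $e$ be their product. If the class is chiral, then $\nu_Y(e)=b_\bY(g)=0$, and we put $u_B=e^2$. Otherwise some $\gamma\in G$ reverses $Y$, and we put $u_B=e\,\gamma e\gamma^{-1}$. In both cases $\nu_Y(u_B)=0$ and $\rot_\cO(u_B)=2\rot_\cO(e)$.
\end{proof}

\begin{lemma}\label{l:periodic}
Let $u$ be a periodic class of order $M$ of a piece $S$.
\begin{enumerate}[(a)]
\item $\sum_{q\|M}(\varphi(q)-1)\le|\chi(S)|$.
\item $M\le6|\chi(S)|$.
\item Suppose that $M=q$ is a power of a prime $p\ge13$, that $u$ fixes a puncture, and that $|\chi(S)|<\frac32q$. Then $S/u$ with its branch points removed is a sphere with three ends. The monodromies at the ends satisfy $\alpha_1+\alpha_2+\alpha_3=0$ in $\Z/q$, and at least two of them are units. If $\alpha_i$ is a unit, then a single point or puncture lies over that end, and $u$ has rotation number $\alpha_i^{-1}/q$ there.
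\end{enumerate}
\end{lemma}

\begin{proof}
The group $\langle u\rangle$ acts faithfully on $H_1(S)$, which has rank $|\chi(S)|+1$. An integer matrix of order $M$ has size at least $\sum_{q\|M,\,q>2}\varphi(q)$. This gives (a). A hyperbolic orbifold with a cusp has $|\chi|\ge\frac16$, which gives (b).

In (c), let $-k$ be the Euler characteristic of the quotient with the branch points removed. There are at most $k+1$ branch points, each of order at least $13$. Thus $|\chi(S)|\ge q(k-\frac{k+1}{13})$, which forces $k=1$. A torus with one end is excluded, because the monodromy at its end would be trivial. The remaining statements hold for any connected cyclic cover of a sphere with three ends.
\end{proof}

Let $L$ be the least common multiple of the orders of the $u_B$. By Lemmas \ref{l:blocks} and \ref{l:periodic}(a),
\begin{equation}\label{e:L}
2La_\cO\in\Z\ \text{ for all }\cO,\qquad \sum_{q\|L}(\varphi(q)-1)\le n.
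\end{equation}

\subsection{Nonseparating curves}

In this subsection and the next, $\Sigma$ is closed and $n=2h-2$. The estimate \eqref{e:L} is slightly too weak for Theorem A, so we improve it for $a_{ns}$.

\begin{prop}\label{p:ns}
The denominator of $a_{ns}$ is at most $C\Lambda(n)$.
\end{prop}

\begin{proof}
Put $M_0=(2\cdot3\cdot5\cdot7\cdot11)^3$. For a block $B$ write $S=S_B$, let $M$ be the order of $\rot_{ns}(u_B)$, and put $M'=M/\gcd(M,M_0)$. It suffices to prove
\begin{equation}\label{e:kappa}
\kappa(M')\le|\chi(S)|.
\end{equation}
Indeed, the least common multiple of the numbers $M'$ over all blocks then has $\kappa\le n$, and the denominator of $a_{ns}$ divides $2M_0$ times this number.

By Lemma \ref{l:periodic}(b), $M\le6|\chi(S)|$. If a prime $p\le11$ divides $M'$, then $\kappa(M')\le M'\le M/8$. If $M'$ has at least two prime factors, all at least $13$, then $\kappa(M')\le M'/6$. So we may assume that $M'=q$ is a power of a prime $p\ge13$.

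Let $v$ be the $p$-primary part of $u_B$, so that $\rot_{ns}(v)$ has order $q$. If $v$ has order greater than $q$, then $|\chi(S)|\ge pq/6$ and we are done. So suppose $v$ has order $q$. A cycle of sides of length greater than $1$ contributes an element of smaller order. Hence $v$ fixes a side of a nonseparating curve. We may assume $|\chi(S)|<\frac32q$, so Lemma \ref{l:periodic}(c) applies.

The boundary of $S$ is null-homologous in $\Sigma$, so $S$ has at least two nonseparating sides. Therefore at least two of the three ends of the quotient come from punctures of $S$. If all three do, then $|\chi(S)|=q$. Otherwise one end, say the third, is a branch point. If $\alpha_3$ is a unit, then $|\chi(S)|=q-1$. If it is not, then $S$ has exactly two sides, both nonseparating, and
$$\rot_{ns}(v)=\frac{\alpha_1^{-1}+\alpha_2^{-1}}q=-\frac{\alpha_3\alpha_1^{-1}\alpha_2^{-1}}q.$$
This has order less than $q$, a contradiction. So \eqref{e:kappa} holds.
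\end{proof}

\subsection{The case $a_{ns}=0$}

\begin{prop}\label{p:zero}
There are absolute constants $\eta>0$ and $h_0$ such that the following holds for $h\ge h_0$. If $a_{ns}=0$ and $a_\cO\ne0$ for some orbit $\cO$, then for some orbit $\cO'$ the number $a_{\cO'}$ is nonzero and has denominator at most $e^{(1-\eta)R}$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of examples with $h\to\infty$ in which every nonzero $a_{\cO'}$ has denominator at least $e^{(1-o(1))R}$. By \eqref{e:L} and Lemma \ref{l:landau}, each such denominator is divisible by almost all primes. Fix $\cO$ with $a_\cO\ne0$. Let $\mathcal P$ be the set of primes in $[\sqrt R,R]$ that divide its denominator. The sum of $\mathcal P$ is $(1-o(1))n$.

Say that a block $B$ {\it carries} $p$ if $p$ divides the order of $u_B$. Every $p\in\mathcal P$ is carried by some block. Call $p\in\mathcal P$ {\it cheap} if exactly one block $B$ carries it and $|B|<\frac32p$.

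\medskip
{\bf Claim 1.} {\it Almost all primes are cheap. The block of a cheap prime $p$ is a single piece $S_p$, and these pieces are distinct.}

By Lemma \ref{l:periodic}(a), each piece of a block carrying $p$ has $|\chi|\ge p-2$. By Lemma \ref{l:periodic}(b), a block carrying several primes of $\mathcal P$ has $|B|$ at least twice their sum. These facts give the second sentence of the claim, and also
$$n\ge\sum_{p\ \mathrm{cheap}}(p-2)+\frac32\sum_{p\in\mathcal P\ \mathrm{not\ cheap}}p.$$
So the last sum is $o(n)$, which proves the claim.

\medskip
Since $|\chi(S_p)|\ge p-2$, we have the following consequence.
\begin{itemize}
\item[$(*)$] Given any set of cheap primes that contains almost all primes, the pieces other than the corresponding $S_p$ have total $|\chi|$ equal to $o(n)$.
\end{itemize}

For cheap $p$, the piece $S_p$ is $g$-invariant. Let $v_p$ be the $p$-primary part of its periodic class $u_B$. It has order $p$ by Lemma \ref{l:periodic}(b). For every $G$-invariant set $\cO'$, the $p$-primary part of $2a_{\cO'}$ in $\Q/\Z$ is $\rot_{\cO'}(v_p)$. In particular $\rot_\cO(v_p)\neq0$, so $v_p$ fixes a puncture and Lemma \ref{l:periodic}(c) applies. There are two types.
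\begin{enumerate}[(I)]
\item All $\alpha_i$ are nonzero. Then $S_p$ has genus $(p-1)/2$ and at most three sides, all fixed by $v_p$, and $|\chi(S_p)|\le p$.
\item One $\alpha_i$ is zero. Then $S_p$ is a sphere, $v_p$ is a rotation, and there are $p$ sides away from its two fixed points.
\end{enumerate}

{\bf Claim 2.} {\it Almost all primes are of type I.}

First, $S_p$ is a periodic piece. Otherwise a pseudo-Anosov class would commute with $v_p$ and descend to a sphere with three ends, which is impossible. So $v_p$ is a power of $g|S_p$. In type II it follows that $g|S_p$ is a rotation of order $p$, and the $p$ sides form one $g$-cycle.

The opposite sides of these curves also form a $g$-cycle of length $p$. It is a different cycle because $p$ is odd. No piece $S_{p'}$ contains it, since the other cycles in these pieces have length at most $3$ or equal to a prime $p'\ne p$. By $(*)$ the remaining pieces have $o(n)$ sides in total, because a piece has at most $3|\chi|$ sides. Thus the primes of type II have sum $o(n)$, which proves the claim.

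\medskip
{\bf Claim 3.} {\it There is an orbit $\cO'$ with $a_{\cO'}\ne0$ whose curves separate $\Sigma$ into parts of genus $j$ and $h-j$, where $R/5\le j\le h/2$.}

By Claim 2 and the prime number theorem for progressions, there is a prime $p\equiv2\pmod3$ of type I in $[R/2,R]$. No nonempty subset of the three numbers $\alpha_i^{-1}$ sums to zero modulo $p$. Indeed,
$$\alpha_1^{-1}+\alpha_2^{-1}=-\frac{\alpha_3}{\alpha_1\alpha_2},\qquad \alpha_1^{-1}+\alpha_2^{-1}+\alpha_3^{-1}=-\frac{\alpha_1^2+\alpha_1\alpha_2+\alpha_2^2}{\alpha_1\alpha_2\alpha_3},$$
and $\Z/p$ has no primitive cube root of unity. So $a_{\cO'}\ne0$ for every $G$-invariant set $\cO'$ that contains a boundary curve of $S_p$.

Since $a_{ns}=0$, all boundary curves of $S_p$ are separating. There are at most three, so one of them cuts off genus at least $(h-R/2)/3\ge R/5$ on the side away from $S_p$. The side containing $S_p$ has genus at least $(p-1)/2\ge R/5$. The orbit of this curve proves the claim.

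\medskip
Almost all primes divide the denominator of $a_{\cO'}$. So for almost all $p$ the piece $S_p$ is of type I and has a boundary curve in $\cO'$. Call these pieces {\it adjacent}. A curve has two sides, so $\cO'$ contains at least $(\frac12-o(1))\pi(R)$ reducing curves. They bound pairwise disjoint subsurfaces $V$ of genus $j$, each with $|\chi(V)|=2j-1$.

The only reducing curve of $\cO'$ in $V$ is $\partial V$. Hence $V$ contains at most one adjacent piece $S_p$, and then $p\le2j+1$. At most $(\frac15+o(1))\pi(R)$ primes $p\le R$ lie in $[2j+1-R/5,\,2j+1]$. So for at least $\pi(R)/4$ of the subsurfaces $V$, the non-adjacent pieces inside $V$ have total $|\chi|$ at least $R/5-2$. Altogether this is at least $(\frac1{10}-o(1))n$, which contradicts $(*)$.
\end{proof}

\subsection{The lower bound}\label{s:lower}

\begin{proof}[Proof of the lower bound in Theorem B(iii)]
Suppose $\scl_G(g)>0$. If $g$ has an essential class of axes, use (i). Otherwise some $a_\cO$ is nonzero, and (ii) and \eqref{e:L} give $\scl_G(g)\ge1/(Cn^2L)$. The second part of \eqref{e:L} bounds $L$ in terms of $n$ alone, and Lemma \ref{l:landau} gives $\log L\le(1+o(1))R$.
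\end{proof}

\begin{proof}[Proof of the lower bound in Theorem A]
By the bound just proved, which does not depend on $G$, we may assume that $h$ is large. Let $\scl_G(g)>0$. If $g$ has an essential class of axes, then $\scl_G(g)\ge1/(Cn^4)$. This suffices, since $\Lambda$ grows faster than any polynomial.

Suppose there is no such class. Then \eqref{e:H}, applied to the restriction of $H_0$ to $G$, gives $H_0(g)=a_{ns}$. If $a_{ns}\ne0$, Propositions \ref{p:sig} and \ref{p:ns} give
$$\scl_G(g)\ge\frac{|a_{ns}|}{64h}\ge\frac1{Ch\Lambda(n)}.$$
If $a_{ns}=0$, Proposition \ref{p:zero} and Theorem B(ii) give $\scl_G(g)\ge e^{-(1-\eta)R}/(Cn^2)$. This exceeds $1/\Lambda(n)$ for large $h$, because $\log\Lambda(n)\sim R$.
\end{proof}

\section{Examples: necklaces and level subgroups}

The next result completes the proof of Theorem A. Together with Lemma \ref{l:landau} it also gives the sharpness statement in Theorem B(iii).

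\begin{thm}
Let $\Sigma$ have genus $h\ge2$ and any number of punctures. There is $g\in MCG(\Sigma)$, a power of which is a multitwist, such that
$$0<\scl(g)\le\frac1{(h-1)\Lambda(2h-2)}.$$
\end{thm}

\begin{proof}
Let $T$ be a nonseparating twist. Then $\scl(T)>0$ by Theorem B(ii). We first recover the bound $\scl(T)=O(1/h)$ of \cite{Kot} in the form we need.

Let $T_1,\dots,T_{2h-1}$ be the twists along a chain of curves whose neighborhood has nonseparating boundary curves. By the chain relation \cite[Proposition 4.12]{FM}, $(T_1\cdots T_{2h-1})^{2h}$ is the product of the two boundary twists. So $H(T_1\cdots T_{2h-1})=H(T)/h$ for every homogeneous quasi-morphism $H$. On the other hand, $T_1\cdots T_{2h-1}$ is conjugate to $(T_1T_3\cdots)(T_2T_4\cdots)$, and each of these two factors is a commuting product. Thus $(2h-1-\frac1h)|H(T)|\le D(H)$, and $\scl(T)\le1/(4h-4)$.

Let $M=\Lambda(2h-2)$, divided by $2$ if $2\,\|\,\Lambda(2h-2)$. Every $q\,\|\,M$ is then at least $3$. For each such $q$ take the compact Riemann surface $y^2=x^q+1$, which has genus $\lfloor(q-1)/2\rfloor$. The automorphism $x\mapsto e^{2\pi ik_q/q}x$ fixes the two points $(0,\pm1)$ and has rotation number $k_q/q$ at both. By the Chinese remainder theorem we can choose the $k_q$ so that $\sum k_q/q\equiv1/M\pmod\Z$.

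Remove invariant disks about the two fixed points. The resulting surfaces have total genus at most $\kappa(M)/2\le h-1$. Add one more surface with two boundary components, containing the punctures and enough genus to bring the total to $h-1$. Join all these surfaces in a cycle by annuli. The result is $\Sigma$, and the core of every annulus is nonseparating.

Define $g$ by the automorphisms above, by the identity on the extra surface, and by any extension over the annuli. A power of $g$ is a multitwist about the cores, and $a_{ns}(g)\equiv\pm2/M\pmod\Z$. After composing with a power of the twist about one core we have $|a_{ns}(g)|=2/M$. By \eqref{e:H} and Bavard duality,
$$0<\scl(g)=\frac2M\scl(T)\le\frac1{(h-1)\Lambda(2h-2)}.\qedhere$$
\end{proof}

In the absence of rotations the gap has a polynomial lower bound.

\begin{cor}
Let $\Sigma$ be closed of genus $h\ge2$, and let $G$ be the level $3$ subgroup or the Torelli group. Then $\gap(G)\ge1/(Ch^4)$.
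\end{cor}

\begin{proof}
By \cite[Section 5]{BBF16}, an element of the level $3$ subgroup either has an essential class of axes or is a multitwist. In the second case all $a_\cO$ are integers. So Theorem B applies. It is shown in the same section that a nontrivial element of the Torelli group either has positive scl in the level $3$ subgroup or has infinite order in the abelianization of the Torelli group. Since scl does not decrease on passing to a subgroup, the bound follows.
\end{proof}

\end{document}
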